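# A Shuffle Theorem for the Classical Reflection Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend $(q,t)$-Catalan combinatorics from the symmetric groups to all other infinite families of finite reflection groups. First, for types $B$ and $D$ and the complex groups $G(m,d,n)$, we express the bigraded Frobenius characteristic of Gordon's quotient of the diagonal coinvariants as a sum over labeled lattice paths. Second, we give pairs of statistics for the $(q,t)$-Fuss–Catalan numbers of types $B$ and $D$. Rotating a path by a half turn exchanges the two statistics. Both results come from one formula, valid at every rational Coxeter–Catalan parameter, which we prove by counting walls in a real hyperplane arrangement.

## 1. Introduction

### 1.1. $(q,t)$-Catalan numbers and $(q,t)$-parking functions

The polynomial
$$q^3+q^2t+qt^2+t^3+qt$$
counts the five Dyck paths with six steps according to two statistics, area and dinv. It is also the Hilbert series of the alternating part of the diagonal coinvariants of $\mathfrak S_3$. Garsia and Haglund proved the corresponding statement for every $\mathfrak S_n$ [GH02]. The *shuffle theorem*, conjectured in [HHLRU05] and proved in [CM18], describes the whole bigraded representation by labeled paths. Its rational version is due to Mellit [Mel21].

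Let $W$ be an irreducible finite Coxeter group of rank $n$ and Coxeter number $h$, and let $p>0$ be coprime to $h$. The rational Cherednik algebra of $W$ has a simple module $L_p$ of graded dimension $[p]_q^n$, whose invariants have graded dimension $\mathrm{Cat}_p(W;q)$ [BEG03, GG12]. Galashin, Lam, Trinh, and Williams obtained both polynomials from distinguished subwords [GLTW22]. They proposed, as next steps, adding the variable $t$ and passing to complex reflection groups.

The variable $t$ already has an algebraic meaning. Answering a conjecture of Haiman [Hai94], Gordon used $L_{h+1}$ to construct a bigraded quotient $R_W$ of the diagonal coinvariants, of dimension $(h+1)^n$ [Gor03]. The construction extends to complex groups and to $p=kh+1$ [BEG03, Val07, Gri10, GG12]. To our knowledge, two combinatorial problems have remained open:

1. Find statistics for the $(q,t)$-Catalan numbers of types $B$ and $D$. Stump proposed a statistic for the specialization $t=1$ and left the second statistic open [Stu10]. See [Obl26] for recent asymptotic work in type $B$.
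2. Find an analogue of the shuffle theorem for $R_W$.

We solve the first problem for the polynomials defined by Cherednik algebras (Theorem 1.3). We solve the second for every infinite family outside type $A$ (Theorem 1.2).

### 1.2. The ring $R_W$

From now on, $W=G(m,d,n)$, where $m,n\ge2$, $d\mid m$, and $(m,d,n)\ne(2,2,2)$. Thus $B_n=G(2,1,n)$ and $D_n=G(2,2,n)$. Put $G=G(m,1,n)$, $e=m/d$, and
$$
h=\begin{cases}m(n-1)&\text{if }e=1,\\ m(n-1)+e&\text{if }e>1,\end{cases}
\qquad
\Delta=\prod_i x_i^{e-1}\prod_{i<j}(x_i^m-x_j^m).
$$
Note that $h>n$. For $p>0$ coprime to $h$, consider the Dunkl operators
$$
y_i=\frac{\partial}{\partial x_i}-\frac ph\sum_s\frac{\partial\alpha_s}{\partial x_i}\,\frac{1-s}{\alpha_s}
$$
on $\mathbb C[x_1,\dots,x_n]$. Here $s$ runs over the reflections of $W$, and the linear form $\alpha_s$ defines the mirror of $s$. Let $L_p$ be the quotient of $\mathbb C[x]$ by the largest proper graded ideal stable under the $y_i$. The group $G$ acts on $L_p$.

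*Gordon's filtration* of $L_{h+1}$ has as its $a$th term the span of all words of length at most $a$ in the $x_i,y_i$, applied to $\Delta$. Let $\chi$ be the character of $G$ afforded by $\Delta$, and set
$$R_W=\operatorname{gr}L_{h+1}\otimes\chi^{-1}.$$
This is a bigraded quotient of $\mathbb C[x,y]$. We record the degrees in $x$ and $y$ by $q$ and $t$. For non-real groups, conventions in the literature vary; the one above is used throughout.

Every $G$-module $M$ splits under the diagonal subgroup into spaces $M_\gamma$ indexed by *colors* $\gamma\in(\mathbb Z/m)^n$, where the monomial $x^\nu$ has color $\nu\bmod m$. The *Frobenius characteristic* $\operatorname{Frob}(M)$ is a series in variables $X_{c,\ell}$ with $c\in\mathbb Z/m$ and $\ell\geq1$. To find the coefficient of $\prod X_{c,\ell}^{n_{c,\ell}}$, cut $[n]$ into blocks of sizes $n_{c,\ell}$, and let $\gamma$ equal $c$ on the block $(c,\ell)$. The coefficient is the Hilbert series of the invariants in $M_\gamma$ of the Young subgroup of these blocks.

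### 1.3. Labeled paths

A *path* is a sequence of integers $0\le\nu_1\le\dots\le\nu_n\le p-1$. It lists the columns of the north steps of a lattice path in an $n\times(p-1)$ rectangle. A *labeling* is a sequence of positive integers $\ell_i$ such that $\ell_i<\ell_{i+1}$ whenever $\nu_i=\nu_{i+1}$. For a real number $a$, write $a^\pm=\max(\pm a,0)$.

**Definition 1.1.** Let $p=h+1$. For a labeled path, set
$$a_i=\nu_i-m(i-1)-(e-1),\qquad \operatorname{area}^\pm=\sum_i a_i^\pm .$$
Let $\operatorname{dinv}$ be the number of pairs $i<j$ such that one of the following holds:

- $a_j=a_i$ and $\ell_i<\ell_j$;
- $a_i<a_j<a_i+m$;
- $a_j=a_i+m$ and $\ell_i>\ell_j$.

**Theorem 1.2.** *For $W=G(m,d,n)$ and $p=h+1$, we have*
$$
\operatorname{Frob}(R_W)=\sum_{(\nu,\ell)}q^{\operatorname{area}^+}\,t^{\operatorname{area}^-}\,(qt)^{\operatorname{dinv}}\prod_{i=1}^n X_{\nu_i-e+1,\ \ell_i}.\tag{1.1}
$$
*In particular, the Hilbert series of $R_W$ is the sum of $q^{\operatorname{area}^+}t^{\operatorname{area}^-}(qt)^{\operatorname{dinv}}$ over the $(h+1)^n$ paths labeled by permutations of $[n]$.*

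### 1.4. $(q,t)$-Fuss–Catalan numbers

Let $W$ be $B_n$ or $D_n$. Multiplication by $\Delta$ identifies $L_p^W$ with the alternating part of $L_{p+h}$. Starting from $L_1=\mathbb C$, define filtrations recursively by
$$
F_aL_{p+h}=\sum_b\ (\text{words of length at most }a-b\text{ in the }x_i,y_i)\cdot\Delta\cdot F_bL_p^W.\tag{1.2}
$$
The *$(q,t)$-Fuss–Catalan number* $\mathrm{Cat}_{kh+1}(W;q,t)$ is the Hilbert series of $\operatorname{gr}L_{kh+1}^W$ [BEG03, GG12]. Bidegree $(a,b)$ means filtration degree $a+b$ and polynomial degree $knh/2+a-b$.

**Theorem 1.3.** *For $k\geq1$, we have*
$$\mathrm{Cat}_{kh+1}(W;q,t)=\sum_\nu q^{\operatorname{area}^++\operatorname{dinv}}\ t^{\operatorname{area}^-+\operatorname{dinv}} .$$
*The sum is over paths $0\le\nu_1\le\dots\le\nu_n\le kh$ whose entries are all even in type $B$, and all of one parity in type $D$. With $b_i=\nu_i/2-k(i-1)$, the statistics are*
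$$
\operatorname{area}^\pm=\begin{cases}\sum_i\big(b_i^\pm+(b_i-k)^\pm\big)&\text{in type }B,\\[2pt] \sum_i2b_i^\pm&\text{in type }D,\end{cases}
$$
$$
\operatorname{dinv}=\sum_{i<j}\min(k+b_j-b_i,\ k+1-b_j+b_i)^+ .
$$

The summand of $\operatorname{dinv}$ is the function used for type $A$ in [Loe05].

**Remark 1.4.** Stump defines $(q,t)$-Fuss–Catalan numbers from powers of the ideal generated by alternants. His modules surject onto the ones above, and he conjectured that they agree [Stu10]. We neither use nor prove that conjecture.

### 1.5. Rational parameters

Now let $p$ be any positive integer coprime to $h$. For integers $s$ and $c$, put
$$
\theta_p=\frac{mp}h,\qquad T_s=\Big\lfloor\frac{sp}h\Big\rfloor,\qquad
\rho_c=\begin{cases}0&\text{if }e\mid c,\\-ep/h&\text{otherwise.}\end{cases}
$$
Index the cells of the rectangle by $(c,i)\in[p-1]\times[n]$. Let
$$\Sigma=\{(c,i):c+\rho_c<(i-1)\theta_p\},\qquad Y(\nu)=\{(c,i):c\le\nu_i\}.$$

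**Definition 1.5.** For a labeled path, set $\operatorname{area}^+=|Y(\nu)\setminus\Sigma|$ and $\operatorname{area}^-=|\Sigma\setminus Y(\nu)|$. For $i<j$, let
$$B_{ij}=\Big\lfloor\frac{\nu_j-\nu_i\pm\frac12}{m}\Big\rfloor .$$
The sign is that of $\ell_j-\ell_i$ if the labels differ, and that of $\nu_j-\nu_i-(j-i)\theta_p$ if they agree. Set
$$
\operatorname{dinv}=\sum_{i<j}\big(2\min(B_{ij},T_{j-i})-\min(B_{ij},T_{j-i-1})-\min(B_{ij},T_{j-i+1})\big).
$$

Suppose $p=h+1$. Then row $i$ of $\Sigma$ is $\{c\le m(i-1)+e-1\}$, and $T_s=s$ for $0\le s\le n$. A pair contributes $1$ to $\operatorname{dinv}$ if $B_{ij}=j-i$, and $0$ otherwise. So we recover Definition 1.1.

**Theorem 1.6.** *For every $p>0$ coprime to $h$, the module $L_p$ carries a filtration by graded $G$-submodules, constructed in Sections 4–5, in which each $x_i$ and $y_i$ has degree at most $1$. The Frobenius characteristic of $\operatorname{gr}L_p\otimes\chi^{-1}$ is the right-hand side of (1.1), with the statistics of Definition 1.5.*

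Here bidegree $(a,b)$ means polynomial degree $|\Sigma|+a-b$ and filtration degree $C+a+b$, where
$$C=\sum_{i<j}(T_{j-i-1}+T_{j-i+1}-2T_{j-i}).$$
Note that $C=0$ when $p\equiv1\pmod h$. We call this filtration the *vertex filtration*. Theorems 1.2 and 1.3 follow by comparing it with (1.2), which we do in Section 7.

### 1.6. Galleries and Coulomb branches

In Section 3, we attach an operator to each gallery in a real hyperplane arrangement. The resulting category is a form of Webster's extension [Web16] of the Coulomb branch algebras of [BFN18]. Its basis theorem and its relation to the Cherednik algebra of $G$ are due to Webster [Web16, Web19], building on [DO03, Gri10]. We include proofs, since we need to control a filtration.

The main step is to generate $L_p$ from a chamber adjacent to a point where exactly $n+1$ walls meet. A gallery that leaves the cone bounded by these walls acts by zero. The other galleries give a basis, and the filtration degree of each basis vector is a signed count of walls.

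This is an algebraic counterpart of the affine pavings of [GKM06]. In type $A$, related modules and pavings come from Hilbert schemes of plane curves [ORS18, GSV24, GK23]; see also [HKW23]. We do not use these geometric results or the shuffle theorem.

### 1.7. Future work

Our method does not reach the exceptional groups. For $p\not\equiv1\pmod h$, we give no description of the vertex filtration other than its construction. For $p=kh+1$ with $k\ge2$, we compare it with (1.2) only on invariants. We also do not treat the mixed Hodge polynomials of the braid Richardson varieties of [GLTW22]. It would be interesting to transport our statistics to their maximal Deograms.

## 2. Type $B$ and Type $D$ Combinatorics

We begin with small cases. Write $[a]=q^{a-1}+q^{a-2}t+\dots+t^{a-1}$. When $k=1$, the areas in Theorem 1.3 are those of Definition 1.1, and $\operatorname{dinv}$ counts the pairs $i<j$ with $a_j-a_i\in\{0,2\}$.

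**Example 2.1.** For $B_2$, the six paths are as follows.

| $\nu$ | $(0,0)$ | $(0,2)$ | $(0,4)$ | $(2,2)$ | $(2,4)$ | $(4,4)$ |
|---|---|---|---|---|---|---|
| $a$ | $(-1,-3)$ | $(-1,-1)$ | $(-1,1)$ | $(1,-1)$ | $(1,1)$ | $(3,1)$ |
| dinv | $0$ | $1$ | $1$ | $0$ | $1$ | $0$ |
| weight | $t^4$ | $qt^3$ | $q^2t^2$ | $qt$ | $q^3t$ | $q^4$ |

Their sum is $[5]+qt$. The $25$ paths labeled by permutations give the Hilbert series $1+2[2]+2[3]+qt+2[4]+[5]$.

**Example 2.2.** For $B_3$, the twenty paths give $[10]+qt[6]+qt[4]$.

For $D_3$, the ten even paths give $[7]+qt[3]$ and the four odd paths give $qt[4]$. The total is the classical $(q,t)$-Catalan number of $\mathfrak S_4$, as it must be, since $D_3=A_3$.

**Remark 2.3.** In both types, the involution $\nu_i\mapsto kh-\nu_{n+1-i}$ preserves $\operatorname{dinv}$ and exchanges $\operatorname{area}^+$ with $\operatorname{area}^-$. Indeed, it sends $b_i$ to $k-b_{n+1-i}$ in type $B$, and to $-b_{n+1-i}$ in type $D$. This proves bijectively that $\mathrm{Cat}_{kh+1}(W;q,t)$ is symmetric in $q$ and $t$.

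**Remark 2.4.** At $t=q^{-1}$, the weight of a path is $q^{\sum\nu_i-|\Sigma|}$. Up to a power of $q$, our sums then become the polynomials $[p]_q^n$ and $\mathrm{Cat}_p(W;q)$ of [GLTW22].

## 3. Walls and Galleries

### 3.1. The arrangement

Fix $p$ coprime to $h$. Then $m\nmid p$. Let $\mathbb A$ be the real affine space with coordinates $u_1,\dots,u_n$, $\theta$, and $r_c$ for $c\in\mathbb Z/m$. Let $P$ be its ring of complex polynomial functions, with fraction field $K$. The *degree* of an element of $K$ always means its degree in the $u_i$. The group $\Gamma=(m\mathbb Z)^n\rtimes\mathfrak S_n$ acts on $\mathbb A$ by translating and permuting the $u_i$.

We use three $\Gamma$-stable families of affine functions, with $i\ne j$ and $b,c\in\mathbb Z$:

- the *roots* $u_i-u_j-mb$;
- the *pair functions* $u_i-u_j-\theta-mb$;
- the *column functions* $u_i-c-r_c$ for $c\not\equiv p$, and $c+r_c-u_i$ for $c\equiv p\pmod m$.

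Their zero sets are the *walls*. Pair and column functions, and their walls, are called *signed*. No two signed functions are proportional. A point is *generic* if it lies on no wall. Two generic points are *equivalent* if no signed wall separates them.

For generic points $\xi,\xi'$, put
$$
\operatorname{dist}(\xi,\xi')=\#\{\text{signed walls separating them}\}-2\,\#\{\text{root walls separating them}\}.
$$
This integer can be negative. Let $Q(\xi',\xi)$ be the product of the signed functions that are positive at $\xi$ and negative at $\xi'$. Set $E(\xi',\xi)=Q(\xi',\xi)/Q(\xi,\xi')$. Then
$$
E(\xi'',\xi')E(\xi',\xi)=E(\xi'',\xi),\qquad w\big(E(\xi',\xi)\big)=E(w\xi',w\xi)\quad(w\in\Gamma).\tag{3.1}
$$

### 3.2. Morphisms

For a root $\alpha$ with reflection $s_\alpha\in\Gamma$, let
$$\partial_\alpha=(1-s_\alpha)\alpha^{-1}=\alpha^{-1}+\alpha^{-1}s_\alpha\in K\rtimes\Gamma .$$
The *nil-Hecke ring* $\mathcal N\subseteq K\rtimes\Gamma$ is generated by $P$, $\Gamma$, and the $\partial_\alpha$. The anti-automorphism $D\mapsto D^{\mathsf t}$ that fixes $K$ and inverts $\Gamma$ sends $\partial_\alpha$ to the usual divided difference. Hence $\mathcal N$ acts on the linear dual $P^*$ by $(D\lambda)(f)=\lambda(D^{\mathsf t}f)$.

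Given generic $\xi,\xi'$, let the *length* of $w\in\Gamma$ be the number of root walls separating $w\xi$ from $\xi'$. Let $A_w$ be the product of the corresponding roots, one for each wall. We use one standard consequence of the basis theorem for nil-Hecke rings [KK86]:
$$
\text{if }\textstyle\sum_wf_ww\in\mathcal N\text{ and }w\text{ has maximal length in its support, then }f_wA_w\in P.\tag{3.2}
$$

**Definition 3.1.** A *morphism* $\xi\to\xi'$ is an element $D=\sum_wf_ww\in\mathcal N$ such that
$$\sum_wf_w\,E(\xi',w\xi)^{-1}\,w\in\mathcal N .$$
Its *order* is $\max_w\big(2\deg f_w-\deg E(\xi',w\xi)\big)$.

By (3.1), morphisms compose, and order is subadditive. Neither notion changes when $\xi$ or $\xi'$ is replaced by an equivalent point. A polynomial $f$ is an endomorphism of order $2\deg f$. An element $w\in\Gamma$ is an isomorphism $\xi\to w\xi$ of order $0$.

### 3.3. Galleries

A *gallery* is a path between generic points that crosses walls one at a time and crosses no wall twice. To each crossing we attach a factor:

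| crossing | factor | order |
|---|---|---|
| signed function $\varphi$, from positive to negative | $\varphi$ | $1$ |
| signed function $\varphi$, from negative to positive | $1$ | $1$ |
| root $\alpha$ | $\partial_\alpha$ | $-2$ |

Each factor is a morphism between points on the two sides of the wall. For a root wall, this holds because those points and their mirror images are all equivalent. The *operator* of the gallery is the product of its factors, with later factors on the left.

**Proposition 3.2.** *Fix generic $\xi,\xi'$. For each $w\in\Gamma$, choose a gallery from $\xi$ to $w^{-1}\xi'$, and let $D_w:\xi\to\xi'$ be its operator followed by $w$. Then $D_w$ has order $\operatorname{dist}(\xi,w^{-1}\xi')$. Every morphism $D:\xi\to\xi'$ is a finite sum $\sum_wD_wg_w$ with $g_w\in P$ and*
$$\operatorname{ord}D_w+2\deg g_w\le\operatorname{ord}D .$$

*Proof.* Expand each $\partial_\alpha$ as $\alpha^{-1}+\alpha^{-1}s_\alpha$. Choosing a reflection folds the gallery and removes a root crossing. Therefore
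$$
D_w=\pm\frac{Q(\xi',w\xi)}{A_w}\,w+(\text{terms of smaller length}).\tag{3.3}
$$
The displayed term has order $\operatorname{dist}(\xi,w^{-1}\xi')$. By subadditivity, this is the order of $D_w$.

Let $w$ have maximal length in the support of $D=\sum f_ww$. By (3.2), both $f_wA_w$ and $f_wA_w\,Q(w\xi,\xi')/Q(\xi',w\xi)$ are polynomials. The two products $Q$ are coprime, so $Q(\xi',w\xi)$ divides $f_wA_w$.

Hence there is $g_w\in P$ such that $D_wg_w$ and $D$ have the same coefficient of $w$. The number $\operatorname{ord}D_w+2\deg g_w$ is the order of that term, so it is at most $\operatorname{ord}D$. Subtract $D_wg_w$ for every $w$ of maximal length, and induct on the length. $\square$

## 4. The Vertex Module

Let $o\in\mathbb A$ be the point with $u_i=(i-1)\theta_p$, $\theta=\theta_p$, and $r_c=\rho_c$.

**Lemma 4.1.** *The walls through $o$ are those of the $n+1$ signed functions*
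$$
\varphi_0=u_1-r_0,\qquad\varphi_i=u_{i+1}-u_i-\theta\quad(1\le i<n),\qquad\varphi_n=p+r_p-u_n .
$$

*Proof.* We have $s\theta_p\in m\mathbb Z$ only when $h\mid s$. Since $n<h$, no root vanishes at $o$, and the only pair functions that vanish are $\varphi_1,\dots,\varphi_{n-1}$.

Suppose that $(i-1)\theta_p=c+\rho_c$. If $e\mid c$, then $h$ divides $m(i-1)$. So either $(i,c)=(1,0)$, or $e=1$ and $(i,c)=(n,p)$. If $e\nmid c$, then $h$ divides $m(i-1)+e$, so $(i,c)=(n,p)$. $\square$

The $\varphi_i$ have independent linear parts. Call a generic point *admissible* if all the $\varphi_i$ are positive there, and fix an admissible point $o_+$ very close to $o$. For $z\in\mathbb A$, let $\delta_z\in P^*$ be evaluation at $z$.

**Definition 4.2.** For generic $\xi$, let $L(\xi)\subseteq P^*$ consist of the vectors $D\delta_o$, where $D:o_+\to\xi$ is a morphism. Let $F_aL(\xi)$ consist of those obtained from morphisms of order at most $a$.

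A morphism $\xi\to\xi'$ of order $b$ sends $F_aL(\xi)$ into $F_{a+b}L(\xi')$.

**Theorem 4.3.** *The space $L(\xi)$ has a basis indexed by the admissible points $\zeta\in\Gamma\xi$, such that $F_aL(\xi)$ is spanned by the basis vectors with $\operatorname{dist}(o_+,\zeta)\le a$.*

*Proof.* For $\zeta=w^{-1}\xi$, choose a gallery from $o_+$ to $\zeta$ as follows. Staying near $o$, first cross the walls of those $\varphi_i$ that are negative at $\zeta$. Then follow a generic segment to $\zeta$. By Lemma 4.1, no wall is crossed twice.

Polynomials act on $\delta_o$ by scalars. So Proposition 3.2 shows that $F_aL(\xi)$ is spanned by the $D_w\delta_o$ with $\operatorname{dist}(o_+,\zeta)\le a$.

If $\zeta$ is not admissible, the first factor of $D_w$ is some $\varphi_i$. This vanishes at $o$, so $D_w\delta_o=0$.

If $\zeta$ is admissible, the gallery crosses no wall through $o$. Since $o$ lies on no root wall, the points of $\Gamma o$ are distinct, and all coefficients of $D_w$ are regular there. By (3.3), $D_w\delta_o$ is a nonzero multiple of $\delta_{wo}$ plus multiples of $\delta_{w'o}$ with $w'$ shorter than $w$. Such vectors are linearly independent. $\square$

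The admissible points of an orbit form a finite set. Since $L(\xi)$ is stable under $P$, the proof also shows that
$$
\{\delta_{wo}: w^{-1}\xi\text{ is admissible}\}\ \text{ is a basis of }L(\xi).\tag{4.1}
$$

## 5. The Cherednik Algebra

### 5.1. A presentation

For a condition on the color $\gamma$, we write $[\text{condition}]\in\mathbb CG$ for the corresponding projection. The rational Cherednik algebra $H$ is generated by $\mathbb C[x]\rtimes G$ and $\mathbb C[y]\rtimes G$, with the relations satisfied by the Dunkl operators:
$$
\begin{aligned}
[y_i,x_j]&=\theta_p\,s_{ij}\,[\gamma_i=\gamma_j+1]\qquad(i\ne j),\\
[y_i,x_i]&=1+\rho_{\gamma_i+1}-\rho_{\gamma_i}-\theta_p\sum_{j\ne i}s_{ij}\,[\gamma_i=\gamma_j].
\end{aligned}\tag{5.1}
$$
The module $L_p$ is the unique simple $H$-module containing a nonzero $G$-invariant vector killed by all the $y_i$.

### 5.2. Standard points

Fix $\frac12>\epsilon_1>\dots>\epsilon_n>0$. For $\gamma\in\mathbb Z^n$, the *standard point* $\xi_\gamma$ has $u=\gamma+\epsilon$ and $\theta=r_c=0$. We identify standard points that differ by a translation in $\Gamma$, so that $\gamma$ is a color. On $\xi_\gamma$, we use the variables $v_i=\gamma_i-u_i$, which respect this identification. Put
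$$\mathbb L=\bigoplus_{\gamma\in(\mathbb Z/m)^n}L(\xi_\gamma).$$

Let $\sigma_i$ exchange entries $i$ and $i+1$ of both $\gamma$ and $v$. Let $\tau$ act on both by $(z_1,\dots,z_n)\mapsto(z_2,\dots,z_n,z_1+1)$. Set $(f_i^+,f_i^-)=(v_i+r_{\gamma_i},1)$ if $\gamma_i\equiv p$, and $(1,v_i+r_{\gamma_i})$ otherwise. Define
$$
s_i=\sigma_i+\theta\,[\gamma_i=\gamma_{i+1}]\,(1-\sigma_i)(v_{i+1}-v_i)^{-1},\qquad
\Phi=f_n^+\tau,\qquad\Psi=\tau^{-1}f_n^- .
$$

**Lemma 5.1.** *The $s_i$ are morphisms of order $0$ between standard points, and $\Phi,\Psi$ are morphisms of order $1$. Every morphism of order at most $a$ between standard points is a $\mathbb C[\theta,r]$-linear combination of products of $s_i,\Phi,\Psi,v_i$ whose orders add up to at most $a$.*

*Proof.* Join $\xi_\gamma$ to $w^{-1}\xi_{\gamma'}$ by a generic segment on which $\theta=r_c=0$. Making $\theta$ slightly positive turns it into a gallery. As we move, renumber the $u_i$ so that their fractional parts always decrease. Three events can occur.

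- Two fractional parts are exchanged, and the colors differ. No wall is crossed, and renumbering contributes $s_i$.
- Two fractional parts are exchanged, and the colors agree. With $\alpha=v_{i+1}-v_i$, we cross the walls of $\alpha-\theta$, $\alpha$, and $-\alpha-\theta$. These have total order $0$ and contribute $\sigma_i\partial_\alpha(\alpha-\theta)=s_i-1$.
- A coordinate passes an integer. One column wall is crossed, and the contribution is $\pm\Phi$ or $\pm\Psi$.

The lemma now follows from Proposition 3.2. $\square$

**Lemma 5.2.** *Put $\omega=s_{n-1}\cdots s_1$. The algebra $H$ acts on $\mathbb L$, with the given colors and operators $s_i$, and with $x_1=\omega^{-1}\Phi$ and $y_1=\Psi\omega$.*

*Proof.* On equal colors, $s_i$ is the transpose of a degenerate Demazure–Lusztig operator. On unequal colors, it is a plain transposition. So the $s_i$ satisfy the Coxeter relations, and together with the colors they define an action of $G$. The definitions give
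$$
\begin{gathered}
v_{i+1}s_i-s_iv_i=s_iv_{i+1}-v_is_i=\theta\,[\gamma_i=\gamma_{i+1}],\\
\Phi s_{i+1}=s_i\Phi,\quad\Psi s_i=s_{i+1}\Psi\quad(i\le n-2),\qquad
\Phi^2s_1=s_{n-1}\Phi^2,\quad\Psi^2s_{n-1}=s_1\Psi^2,\\
\Phi\Psi=v_n+r_{\gamma_n},\qquad\Psi\Phi=v_1+1+r_{\gamma_1+1}.
\end{gathered}\tag{5.2}
$$
By the second line, $x_1$ and $y_1$ commute with $s_2,\dots,s_{n-1}$. We may thus define $x_i,y_i$ by conjugation. Since $\Phi^2=\omega^2x_2x_1$ and $\omega^2s_1=s_{n-1}\omega^2$, the same line shows that $s_1$ commutes with $x_2x_1$. Hence the $x_i$ commute, and likewise the $y_i$.

Set $v_{n+1}=v_1+1$, $\gamma_{n+1}=\gamma_1+1$, and $s_n=\tau^{-1}s_{n-1}\tau=\tau s_1\tau^{-1}$. The first line of (5.2) gives
$$
[y_1,x_n]\,s_{1n}=\Psi s_{n-1}\Phi-\Phi s_1\Psi=f_{n+1}^-s_nf_{n+1}^+-f_n^+s_nf_n^-=\theta\,[\gamma_n=\gamma_1+1].
$$
Iterating that line also gives $\omega^{-1}v_n\omega=v_1+\theta\sum_{j>1}s_{1j}[\gamma_1=\gamma_j]$. Therefore
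$$
[y_1,x_1]=\Psi\Phi-\omega^{-1}\Phi\Psi\omega=1+r_{\gamma_1+1}-r_{\gamma_1}-\theta\sum_{j>1}s_{1j}[\gamma_1=\gamma_j].
$$
On $\mathbb L$, the functions $\theta$ and $r_c$ act by $\theta_p$ and $\rho_c$. Conjugating the last two identities by $\mathfrak S_n$ yields (5.1). $\square$

By (5.2), each $v_i$ acts as an element of $H$ of degree at most $2$ in $x$ and $y$. So Lemma 5.1 gives
$$
\text{morphisms of order }\le a\text{ between standard points act as elements of }H\text{ of degree }\le a.\tag{5.3}
$$

**Proposition 5.3.** *The $H$-module $\mathbb L$ is isomorphic to $L_p$.*

*Proof.* A point of $\Gamma\xi_\gamma$ is admissible exactly when $0<u_1<\dots<u_n<p$. Such points are the increasing rearrangements of the vectors $\mu+\epsilon$, where $\mu\in\{0,\dots,p-1\}^n$ has color $\gamma$. Write $\delta(\mu)$ for the corresponding vector in (4.1). Then $v_i$ acts on $\delta(\mu)$ by
$$\mu_i-\theta_p\cdot\#\{j:\mu_j+\epsilon_j<\mu_i+\epsilon_i\}.$$

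The colors and the $v_i$ separate these vectors, so a nonzero submodule contains some $\delta(\mu)$. A gallery between the admissible points for $\mu$ and $\mu'$ crosses no wall through $o$. By (3.3), the associated morphism sends $\delta(\mu)$ to a vector with nonzero coefficient of $\delta(\mu')$. So $\mathbb L$ is simple, by (5.3).

On $\delta(0)$ we have $v_{i+1}-v_i=\theta_p$ and $v_n=0$. Hence $\delta(0)$ is $G$-invariant and is killed by $\Psi$. $\square$

The *vertex filtration* of $L_p$ is the one obtained from Definition 4.2 through this isomorphism. The vector $\delta(\mu)$ has polynomial degree $\sum\mu_i$. The basis vectors of Theorem 4.3 are homogeneous too, since the reflections $s_\alpha$ preserve $\sum u_i$.

## 6. Enumeration

### 6.1. Counting walls

An admissible point $\zeta\in\Gamma\xi_\gamma$ determines a path $\nu_i=\lfloor u_i\rfloor$. We label it by the relative order of the fractional parts of the $u_i$.

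**Lemma 6.1.** *We have $\operatorname{dist}(o_+,\zeta)=\operatorname{area}^++\operatorname{area}^-+2\operatorname{dinv}+C$.*

*Proof.* The column wall $u_i=c+r_c$ cannot separate the two points if $c\le0$ or $c\ge p$. For other $c$, it separates them exactly when $(c,i)$ lies in just one of $\Sigma$ and $Y(\nu)$. These walls contribute the two areas.

Fix $i<j$, and put $s=j-i$. Consider the functions
$$u_j-u_i-\theta-mb,\qquad u_j-u_i+\theta-mb,\qquad u_j-u_i-mb .$$
At $o_+$, they are positive exactly for $b\le T_{s-1}$, $b\le T_{s+1}$, and $b\le T_s$, respectively. At $\zeta$, each is positive exactly for $b\le B_{ij}$. So the pair $(i,j)$ contributes $c_s(B_{ij})$, where
$$c_s(B)=|B-T_{s-1}|+|B-T_{s+1}|-2|B-T_s| .$$
Substituting $|B-T|=B+T-2\min(B,T)$ completes the proof. $\square$

### 6.2. Young subgroups

Let $J$ be a partition of $[n]$ into intervals on which $\gamma$ is constant. Let $\mathfrak S_J$ be its Young subgroup, with Poincaré polynomial $\mathcal P_J$. Let $N$ be the number of pairs $i<j$ in a common block. Taking products over these pairs, set
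$$
\partial_J=\Big(\sum_{w\in\mathfrak S_J}\operatorname{sgn}(w)\,w\Big)\prod(u_i-u_j)^{-1}\in\mathcal N,\qquad
\Omega^\pm=\prod(u_i-u_j\mp\theta).
$$

Define $\xi_\gamma^\pm$ by making $\theta$ slightly positive or negative, and then bringing the $\epsilon_i$ in each block much closer together than $|\theta|$. Exactly $N$ walls separate $\xi_\gamma$ from $\xi_\gamma^\pm$, all of them pair walls. We obtain morphisms $\iota^\pm:\xi_\gamma\to\xi_\gamma^\pm$ of order $-N$ and $\pi^\pm:\xi_\gamma^\pm\to\xi_\gamma$ of order $N$:
$$\iota^+=\partial_J\Omega^+,\qquad\pi^+=1,\qquad\iota^-=\partial_J,\qquad\pi^-=\Omega^- .$$
Let $M^+$ and $M^-$ be the alternating and invariant parts of $L(\xi_\gamma)$, respectively, under $\mathfrak S_J\subseteq G$. Write $\operatorname{Hilb}$ for the Hilbert series of a filtration, in a variable $z$.

**Lemma 6.2.** *The map $\iota^\pm$ identifies $F_aM^\pm$ with $F_{a-N}\big(\partial_JL(\xi_\gamma^\pm)\big)$, and its inverse is $\pi^\pm/|\mathfrak S_J|$. Moreover,*
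$$\operatorname{Hilb}L(\xi_\gamma^\pm)=z^{-N}\,\mathcal P_J(z^2)\operatorname{Hilb}M^\pm .$$

*Proof.* We have $\partial_J^{\mathsf t}(\Omega^\pm)=|\mathfrak S_J|$. Hence $\iota^\pm\pi^\pm\partial_J=|\mathfrak S_J|\,\partial_J$, and $\pi^\pm\iota^\pm/|\mathfrak S_J|$ is idempotent. We identify these idempotents through their transposes on $P$. Note that $1-s_i^{\mathsf t}=(\alpha-\theta)\partial_\alpha^{\mathsf t}$ for $\alpha=u_i-u_{i+1}$.

The operator $\partial_J^{\mathsf t}\Omega^-$ kills the image of each $1-s_i^{\mathsf t}$, and it multiplies invariants by $|\mathfrak S_J|$. So it is the symmetrizer.

The operator $\Omega^+\partial_J^{\mathsf t}$ kills the fixed space of each $s_i^{\mathsf t}$, and its image is alternating. It is injective on alternating vectors, because their terms of top degree are antisymmetric polynomials. So it is the antisymmetrizer. This proves the first assertion.

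The nil-Hecke algebra of $\mathfrak S_J$ acts by endomorphisms of $\xi_\gamma^\pm$. Choose homogeneous bases $\{g\}$ and $\{g^*\}$ of $\mathbb C[u]$ over $\mathbb C[u]^{\mathfrak S_J}$, dual under $\partial_J^{\mathsf t}$. The elements $g\,\partial_J\,g^*$ are orthogonal idempotents of order $0$ with sum $1$. Therefore
$$
F_aL(\xi_\gamma^\pm)=\bigoplus_g\ g\cdot F_{a-2\deg g}\big(\partial_JL(\xi_\gamma^\pm)\big),\tag{6.1}
$$
which gives the second assertion. $\square$

All these maps respect the grading by $\sum v_i$, so the lemma holds in each polynomial degree.

Number the blocks of $J$ by increasing $\epsilon$. A *$J$-labeling* of a path uses each block as a label as many times as its size, and only on steps whose column $\nu_i$ has the color of that block.

**Proposition 6.3.** *The bigraded Hilbert series of $\operatorname{gr}M^\pm$ is the sum of $q^{\operatorname{area}^+}t^{\operatorname{area}^-}(qt)^{\operatorname{dinv}}$ over $J$-labeled paths, with the following rules.*

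1. *For $M^+$, labels increase strictly in each column, and $\operatorname{dinv}$ is as in Definition 1.5.*
2. *For $M^-$, labels increase weakly in each column, and the sign for equal labels in Definition 1.5 is reversed.*

*Proof.* Apply Theorem 4.3 to $\xi_\gamma^\pm$. Its admissible translates fall into classes of $|\mathfrak S_J|$ equivalent points, obtained by permuting the $\epsilon_i$ within blocks. The condition $u_{i+1}-u_i>\theta$ forbids equal labels in a column if $\theta>0$, and allows them if $\theta<0$. So the classes correspond to the labeled paths in the statement.

In each class, let $\zeta$ be the point whose fractional parts increase with $\nu_i-i\theta_p$ within each block. It is the member separated from $o_+$ by the most root walls. The class therefore contributes $z^{\operatorname{dist}(o_+,\zeta)}\mathcal P_J(z^2)$ to $\operatorname{Hilb}L(\xi_\gamma^\pm)$.

The count in Lemma 6.1 changes only for pairs $i<j$ with equal labels. For such a pair, write $\nu_j-\nu_i=mb$ and $s=j-i$. The pair walls contribute
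$$
|b-1-T_{s-1}|+|b-T_{s+1}|\ \text{ for }\xi_\gamma^+,\qquad
|b-T_{s-1}|+|b-1-T_{s+1}|\ \text{ for }\xi_\gamma^- .
$$
The number of separating root walls is $b-T_s$ if $b>T_s$, and $T_s-b+1$ otherwise. Since $T_{s-1}\le T_s\le T_{s+1}$, the total contribution is as follows.

| | $b>T_s$ | $b\le T_s$ |
|---|---|---|
| $\xi_\gamma^+$ | $c_s(b)-1$ | $c_s(b-1)-1$ |
| $\xi_\gamma^-$ | $c_s(b-1)-1$ | $c_s(b)-1$ |

The inequality $b>T_s$ is equivalent to $\nu_j-\nu_i>s\theta_p$. So each entry is $c_s(B_{ij})-1$, with $B_{ij}$ given by the stated rule. Hence
$$\operatorname{dist}(o_+,\zeta)=\operatorname{area}^++\operatorname{area}^-+2\operatorname{dinv}+C-N .$$
Now divide by $z^{-N}\mathcal P_J(z^2)$, using Lemma 6.2. Finally, the polynomial degree is $\sum\nu_i=|\Sigma|+\operatorname{area}^+-\operatorname{area}^-$. $\square$

*Proof of Theorem 1.6.* The filtration has the stated properties by Section 5. Twisting by $\chi^{-1}$ lowers each color by $e-1$ and turns alternating vectors into invariants. The statistics do not depend on the relative order of labels of different colors. So Proposition 6.3(1) computes every coefficient of the Frobenius characteristic. $\square$

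## 7. Gordon's Filtration

### 7.1. Returning to the vertex

In this section, $p=kh+1$ and $J$ has a single block, so that $N=\binom n2$. Put $\eta=m/h$.

Translate $o$ and $o_+$ by the element $u_i\mapsto u_i-mk(i-1)$ of $\Gamma$, and call the results $o'$ and $o'_+$. We may use them in place of $o$ and $o_+$ in Definition 4.2. At $o'$, we have $u_i=(i-1)\eta$ and $\theta=mk+\eta$.

Let $\zeta_0$ be obtained from $o'_+$ by keeping the $r_c$, setting $\theta=mk-1$, and moving all the $u_i$ very close to one value between $u_1$ and $u_n$.

**Lemma 7.1.** *The vector $\lambda=\partial_J\delta_{o'}$ lies in $F_{-N}L(\zeta_0)$. Some morphism $\zeta_0\to o'_+$ of order $N$ sends $\lambda$ to $\delta_{o'}$.*

*Proof.* If $e=1$, the numbers $c+\rho_c$ are integers, and $(n-1)\eta=1$. If $e>1$, they lie in $\mathbb Z\cup(\mathbb Z-e/h)$, and $(n-1)\eta=1-e/h$. In both cases, none lies strictly between $0$ and $(n-1)\eta$. Since $\varphi_0$ and $\varphi_n$ are positive at $o_+$, no column wall separates $o'_+$ from $\zeta_0$.

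As $n\eta<m$, the separating pair walls are those of the factors of
$$\Omega=\prod_{i<j}(u_i-u_j-\theta+mk).$$
These factors are negative at $o'_+$ and positive at $\zeta_0$. So $1:o'_+\to\zeta_0$ and $\Omega:\zeta_0\to o'_+$ both have order $N$. The endomorphism $\partial_J$ of $\zeta_0$ has order $-2N$, which gives the first claim.

The vector $\lambda$ is a combination of the $\delta_{wo'}$ for $w\in\mathfrak S_n$, with nonzero coefficients. If $w\ne1$, then $wo'$ satisfies $u_i=u_j+\eta$ for some $i<j$, so $\Omega$ vanishes there. It does not vanish at $o'$. Hence $\Omega\lambda$ is a nonzero multiple of $\delta_{o'}$. $\square$

*Proof of Theorem 1.2.* Take $k=1$ and $\gamma=(e-1,\dots,e-1)$. At $\zeta_0$, we have $0<\theta<m$, and $c+r_c<u_i$ exactly when $c\le e-1$. So $\zeta_0$ is equivalent to $\xi_\gamma^+$.

By Lemmas 6.2 and 7.1, $\lambda$ is an alternating vector in $F_0L(\xi_\gamma)$. Moreover, some morphism $\xi_\gamma\to o'_+$ of order at most $0$ sends it to $\delta_{o'}$. It follows that $F_a\mathbb L$ is spanned by the images of $\lambda$ under morphisms of order at most $a$ between standard points. By (5.3), it is spanned by words of length at most $a$ in the $x_i,y_i$, applied to $\lambda$.

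The vector $\lambda$ has character $\chi$ and polynomial degree $\sum_i\big(m(i-1)+e-1\big)=\deg\Delta$. Every polynomial with this character and degree is a multiple of $\Delta$. So the vertex filtration is Gordon's filtration, and Theorem 1.6 applies. $\square$

### 7.2. The shift functor

For the rest of the paper, $m=2$. Thus $e=2$ in type $B$, and $e=1$ in type $D$. The space $L_p^W$ is the sum of the $\mathfrak S_n$-invariants in color $(0,\dots,0)$ and, in type $D$ only, in color $(1,\dots,1)$.

**Lemma 7.2.** *Multiplication by $\Delta$ identifies $L_p^W$ with the alternating part of $L_{p+h}$, and it matches their vertex filtrations.*

*Proof.* Let $\operatorname{sh}$ be the translation of $\mathbb A$ that adds $2$ to $\theta$ and subtracts $2(e-1)$ from $r_1$. It permutes the signed functions and commutes with $\Gamma$. After composition with $u_i\mapsto u_i+2(i-1)$, it carries the point $o$ and the functions $\varphi_i$ for $p$ to those for $p+h$. So it identifies $L(\xi)$ for $p$ with $L(\operatorname{sh}\xi)$ for $p+h$, as filtered spaces.

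Let $\gamma$ be one of the constant colors above, and let $\gamma'$ be obtained by adding $e-1$ to each entry. The points $\operatorname{sh}\xi_\gamma^-$ and $\xi_{\gamma'}^+$ are equivalent. By Lemma 6.2, $S=\pi^+\iota^-$ is a filtered isomorphism from the invariants of color $\gamma$ in $L_p$ onto the alternating vectors of color $\gamma'$ in $L_{p+h}$. Its inverse is a scalar multiple of $S'=\pi^-\iota^+$.

Let $Z$ and $Z'$ be the endomorphisms of $\operatorname{sh}\xi_\gamma$ and $\xi_{\gamma'}$ given by the $j$th elementary symmetric function of $x_1^2,\dots,x_n^2$. We claim that $S$ intertwines them.

Keep only the terms of top degree in the coefficients of an operator. At this level, translations commute with functions, $s_i$ becomes $\sigma_i$, and $x_i^2$ becomes $-u_i$ times a translation of $u_i$. So $Z$ and $Z'$ have the same top part, and this part is central. Hence $S'(SZ-Z'S)$ has order less than $2j$.

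On the other hand, this endomorphism raises polynomial degree by $2j$. A product in Lemma 5.1 can do so only if it contains at least $2j$ factors $\Phi$. So the endomorphism is zero, which proves the claim.

The source and target of $S$ are cyclic over $\mathbb C[x_1^2,\dots,x_n^2]^{\mathfrak S_n}$. The source is generated by $1$ or by $x_1\cdots x_n$, and the target by $\Delta$ times that element. Since $S$ is homogeneous, it is a nonzero scalar times multiplication by $\Delta$. $\square$

### 7.3. Factoring galleries

Let $k\ge2$. For $0\le j\le k$, let $\zeta_j$ be a generic point with all $u_i$ very close to $\frac12$, and with
$$\theta=2(k-j)-1,\qquad r_0=0,\qquad r_1=-2(e-1)(k-j).$$
Up to equivalence, $\zeta_0$ is the point of Lemma 7.1, $\zeta_{k-1}$ is $\xi^+_{(e-1,\dots,e-1)}$, and $\zeta_k$ is $\xi^-_{(0,\dots,0)}$. Let $\kappa=0$ in type $B$, and let $\kappa\in\{0,1\}$ in type $D$.

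**Lemma 7.3.** *Every point of $\Gamma\xi^-_{(\kappa,\dots,\kappa)}$ can be reached from $\zeta_0$ by a gallery passing through a point of $\Gamma\zeta_{k-1}$.*

*Proof.* Moving the endpoint within its chamber, we may assume that it has $\theta=-1$ and $u_i$ very close to $\frac12+\kappa+2\mu_i$, where $\mu\in\mathbb Z^n$. Put
$$g_2(a)=\lfloor a/k\rfloor,\qquad g_1(a)=a-g_2(a).$$
Both functions are weakly increasing and vanish at $0$. (Splittings of this kind are familiar from line bundles on Coulomb branches [BFN21].)

As intermediate point, take $\zeta_{k-1}$ with $u_i$ translated by $2g_1(\mu_i)$. Order its small perturbations by decreasing fractional part of $\mu_i/k$, from lowest to highest, and break ties as in $\zeta_0$.

For each family of parallel signed walls, the table gives the signed number crossed on each leg.

| walls | first leg | second leg |
|---|---|---|
| pair $(i,j)$ | $g_1(\mu_i+k)-g_1(\mu_j)$ | $g_2(\mu_i+k)-g_2(\mu_j)$ |
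| even column | $g_1(\mu_i)$ | $g_2(\mu_i)$ |
| odd column, type $B$ | $g_1(\mu_i-k)$ | $g_2(\mu_i-k)$ |
| odd column, type $D$ | $g_1(\mu_i)$ | $g_2(\mu_i)+\kappa$ |

The two entries of a row never have opposite signs. So no signed wall is crossed twice.

For root walls, first suppose that $\mu_i>\mu_j$. If both $g_1$ and $g_2$ distinguish $\mu_i$ from $\mu_j$, then $u_i-u_j$ increases on both legs. If $g_1(\mu_i)=g_1(\mu_j)$, then $\mu_i/k$ has the smaller fractional part, so $u_i-u_j$ is slightly positive at the intermediate point. If $g_2(\mu_i)=g_2(\mu_j)$, it has the larger fractional part, so $u_i-u_j$ is slightly less than $2(\mu_i-\mu_j)$ there. In each case, no root wall is crossed twice. Finally, if $\mu_i=\mu_j$, the first leg crosses no root wall for this pair. $\square$

*Proof of Theorem 1.3.* We show by induction on $k$ that the vertex filtration agrees with (1.2) on $L_{kh+1}^W$. The case $k=1$ was settled in the proof of Theorem 1.2.

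Let $k\ge2$. By induction and Lemma 7.2, the filtration (1.2) on $L_{kh+1}$ is generated under $H$ by the vertex filtration on the alternating part. In particular, each of its terms is contained in the corresponding term of the vertex filtration.

For the reverse inclusion, take an invariant vector of color $(\kappa,\dots,\kappa)$ and vertex degree at most $a$. By Lemmas 6.2 and 7.1, it equals $\pi^-D\lambda$ for a morphism $D:\zeta_0\to\xi^-_{(\kappa,\dots,\kappa)}$ of order at most $a$.

By Proposition 3.2 and Lemma 7.3, $D$ is a sum of composites $D''D'$ through $\zeta_{k-1}$, with $\operatorname{ord}D''+\operatorname{ord}D'\le a$. By (6.1) and Lemma 6.2, each $D'\lambda$ is a sum of vectors $g\,\iota^+\lambda'$, where $\lambda'$ is alternating of vertex degree at most $\operatorname{ord}D'-2\deg g$. The morphism $\pi^-D''g\,\iota^+$ joins standard points and has order at most $\operatorname{ord}D''+2\deg g$. By (5.3), our vector lies in the $a$th term of (1.2). This completes the induction.

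It remains to apply Proposition 6.3(2) with a single block. For $p=kh+1$, we have $T_s=ks$ for $0\le s\le n$. A pair $i<j$ therefore contributes $\big(k-|B_{ij}-k(j-i)|\big)^+$ to $\operatorname{dinv}$. The number $B_{ij}-k(j-i)$ equals $b_j-b_i$ if $b_j\le b_i$, and $b_j-b_i-1$ otherwise. This is the stated formula for $\operatorname{dinv}$.

In type $D$, row $i$ of $\Sigma$ consists of all $c\le2k(i-1)$. In type $B$, it consists of the even $c\le2k(i-1)$ and the odd $c<2ki$. Comparing with $Y(\nu)$ gives the stated areas. $\square$
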